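\documentclass[10pt]{amsart}
\usepackage{amsmath,amsthm,amsfonts,amssymb}
\usepackage{hyperref}

\newcommand{\C}{{\mathbb C}}
\newcommand{\R}{{\mathbb R}}
\newcommand{\Q}{{\mathbb Q}}
\newcommand{\PP}{{\mathbb P}}
\newcommand{\OO}{{\mathcal O}}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\mult}{mult}

\newtheorem{thm}[subsection]{Theorem}
\newtheorem{cor}[subsection]{Corollary}
\newtheorem{lemma}[subsection]{Lemma}
\newtheorem{prop}[subsection]{Proposition}
\newtheorem{ex}[subsection]{Example}
\numberwithin{equation}{section}

\begin{document}

\title{Holomorphic forms, fibrations and Koll\'ar's inequality}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove a quantitative theorem of Castelnuovo-de Franchis type for holomorphic forms of any degree below the dimension. If $X$ is an $n$-dimensional variety of general type and $0<k<n$, then $X$ has a rational fibration over a base of dimension at most $k$ whose general fibre $F$ satisfies
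$h^{k,0}(X)\,(\deg F)^{1/\dim F}\le C_n\vol(X)$.
Here the degree is taken under a pluricanonical map of index depending only on $n$. It follows that Koll\'ar's inequality $\chi(\omega_X)\ge 0$ holds for all varieties of general type up to an error term, which is small compared with the volume unless $X$ is covered by subvarieties of small degree. The error term has optimal order in every odd dimension $n\ge3$. Nothing is assumed about the fundamental group. When the algebraic fundamental group is generically large, the error disappears in a tower of covers, and we obtain Koll\'ar's conjecture in this case.
\end{abstract}

\maketitle

This paper grew out of the question of what a large fundamental group has to do with the sign of an Euler characteristic. Koll\'ar \cite[18.12.1]{kollar} conjectured that $\chi(\omega_X)\ge0$ when $X$ is a smooth projective variety with generically large fundamental group. Green and Lazarsfeld \cite{gl} proved this inequality for varieties of maximal Albanese dimension, Gromov \cite{gromov} for K\"ahler-hyperbolic ones, and Deng and Wang \cite{dw} in the presence of a generically large complex linear representation. Arapura \cite{arapura} proposed a general explanation for such results. He conjectured that if every curve in $X$ has infinite monodromy in a tower of \'etale covers, then the cohomology of the covers outside the middle degree is negligible compared with their degree. He proved this for finite Albanese maps and Kodaira fibrations.

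We will show that, for holomorphic forms, this kind of vanishing is the limiting case of an inequality which holds on every projective variety. The covers only serve to raise the degrees of subvarieties. To state the inequality, let $T^k(X)$ be the smallest sub Hodge structure of $H^k(X,\Q)$ whose complexification contains $H^{k,0}(X)$, and let $\tau_k(X)\ge h^{k,0}(X)$ be its dimension. A {\em fibration} will mean a dominant rational map with irreducible general fibre. We allow the base to be a point, and we replace fibres by their closures. The letter $C_n$ stands for various constants depending only on $n$.

\begin{thm}\label{thm:fib}
Let $X$ be a smooth complex projective variety of dimension $n$. Let $\phi:X\to\PP^N$ be a morphism which is birational onto its image, and let $L=\phi^*\OO(1)$. For each $0<k<n$, there is a fibration $X\dashrightarrow B$ with $\dim B\le k$ whose general fibre $F$, of dimension $r$, satisfies
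$$\tau_k(X)\,(L^r\cdot F)^{1/r}\le C_n\vol\big(K_X+(2n+1)L\big).$$
The fibration is equivariant for all automorphisms of $(X,L)$.
\end{thm}

When $X$ has general type, we can take for $\phi$ a resolution of the $m$-canonical map $\phi_m$. By work of Hacon-McKernan, Takayama and Tsuji \cite{hm,takayama}, this is birational for some $m$ depending only on $n$. The right side is then at most a constant times the canonical volume $\vol(X)$. Chen and Jiang \cite{cj} proved that $h^{k,0}(X)$ is bounded linearly in terms of $\vol(X)$. This order of growth is attained by the product of a varying $k$-fold with a fixed variety. The first corollary says that it is attained only when there is a fibration of this kind. It can be viewed as a higher degree analogue of the theorem of Castelnuovo and de Franchis, or of Gromov's theorem \cite{gromov1} that a positive first $L^2$-Betti number forces a map to a curve.

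\begin{cor}\label{cor:cdf}
Fix $0<k<n$ and $c>0$. There is a birationally bounded family of varieties of dimension at least $n-k$, such that every smooth projective $n$-fold of general type with $h^{k,0}(X)\ge c\vol(X)$ has a fibration whose general fibre belongs to this family.
\end{cor}

The second corollary is Koll\'ar's inequality with an error term.

\begin{cor}\label{cor:chi}
Let $X$ be a smooth projective $n$-fold of general type such that $\phi_m$ is birational. Let $\delta$ be the minimum of $(\deg\phi_m(W))^{1/\dim W}$ over the positive dimensional subvarieties $W$ through a very general point. Then $h^{k,0}(X)\le C_nm^n\vol(X)/\delta$ for all $k<n$, and
$$\chi(\omega_X)\ge -C_nm^n\,\frac{\vol(X)}{\delta}.$$
In particular, if $X$ is not covered by curves of geometric genus less than $g$, then $\chi(\omega_X)\ge -C_n\,g^{-1/(2n)}\vol(X)$.
\end{cor}

Up to the constants, the theorem is optimal for $k=n-1$, and the displayed bound on $\chi(\omega_X)$ is optimal for odd $n\ge 3$ (examples \ref{ex:product} and \ref{ex:hyper}). For $k<n-1$, we do not know whether the exponent $1/r$ can be improved. Products of curves suggest $(n-k)/r$.

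Applying the theorem to \'etale covers gives $\chi(\omega_X)\ge0$ whenever the algebraic fundamental group is generically large (corollary \ref{cor:tower}). It also gives the power saving $\tau_k=O(|G|^{1-1/n})$ for covers with simple Galois group $G$, unless they come from a variety of dimension at most $k$ (corollary \ref{cor:simple}). We should emphasize that our results concern $T^k$. We do not treat the rest of the cohomology, or the general Hodge modules allowed in Arapura's conjecture.

Theorem \ref{thm:fib} is deduced from theorem \ref{thm:main}, which improves the bound on $\tau_{n-1}$ coming from the Lefschetz hyperplane theorem by a factor of the Seshadri constant. For the proof, we take a hyperplane section $Y$ and construct a divisor $S\subset X\times Y$ which is very singular along the diagonal. The identity of $T^{n-1}(X)$ gives a middle degree class on $S$, and the Hodge-Riemann relations compare the square of its trace with its self intersection. In dimension one, this comparison is the inequality of Castelnuovo and Severi for correspondences. The closest earlier work that we know of is by Xu \cite{xu}. There a tensor of primitive classes and jets along the diagonal are used to pass from Seshadri constants to bounds on the cohomology of varieties with numerically trivial canonical class, and we claim no priority for that idea. Here the canonical class is arbitrary, and the issue is to get the right dependence on it while knowing nothing about special points. We also rely on the differentiation argument of Ein, K\"uchle and Lazarsfeld \cite{ekl}.

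\section{Transcendental cohomology}

This section collects some elementary Hodge theory. Varieties are complex and irreducible. Divisors, line bundles and their classes are written additively, and pull backs are often left implicit. Throughout the paper, $a\lesssim b$ means that $a\le Cb$, where $C$ depends only on the dimension.

\begin{lemma}\label{lemma:T}
Let $g:W\to X$ be a morphism of smooth projective varieties, and let $T=T^k(X)$.
\begin{enumerate}
\item[(a)] If $\dim g(W)<k$, then $g^*T=0$.
\item[(b)] If $\dim g(W)\le k$, then $g^*(aT)=0$ for every divisor class $a$ on $X$. If $\dim W=k$, then $b\,g^*T=0$ for every divisor class $b$ on $W$.
\item[(c)] If $\dim X=k+1$, then $aa'T=0$ for all divisor classes $a,a'$ on $X$.
\item[(d)] If $k<\dim X$ and $W\subset X$ is a nef and big divisor, then $g^*$ embeds $T$ in $T^k(W)$.
\end{enumerate}
\end{lemma}

\begin{proof}
A morphism of rational Hodge structures which kills $H^{k,0}(X)$ kills $T$. In (a), (b) and (c), the image of a holomorphic $k$-form is zero because its holomorphic degree is too large. In (d), the preimage of $T^k(W)$ contains $H^{k,0}(X)$, and therefore $T$. By Kawamata-Viehweg vanishing $H^k(X,\OO(-W))=0$, so $g^*$ is injective on $H^{k,0}(X)$. Since $T$ is polarizable, the kernel of $g^*|_T$ has a complementary sub Hodge structure in $T$. This complement contains $H^{k,0}(X)$, so it equals $T$.
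\end{proof}

\begin{lemma}\label{lemma:deligne}
Let $S$ be a smooth member of a base point free linear system on a smooth projective variety $Z$. If $x\in H^*(Z,\R)$ satisfies $x\cdot[S]=0$, then $x|_S=0$.
\end{lemma}

\begin{proof}
The universal divisor $\mathcal S$ is a projective bundle over $Z$. Its cohomology is generated over $H^*(Z)$ by the hyperplane class of the linear system, which is zero on $S$. Hence $H^*(Z)$ and $H^*(\mathcal S)$ have the same image in $H^*(S)$. By Deligne \cite[4.1.1, 4.2.6]{deligne}, this image is the space of monodromy invariants, and the monodromy is semisimple. Therefore the Poincar\'e pairing is nondegenerate on the image. The hypothesis says that $x|_S$ is orthogonal to it.
\end{proof}

\section{Seshadri constants}

Let $L$ be a nef line bundle on a smooth projective variety $X$. Recall that
$$\epsilon(L,x)=\inf_{C\ni x}\frac{L\cdot C}{\mult_xC},$$
where $C$ runs over irreducible curves. We write $\epsilon(L)$ for the value at a very general point. Suppose that $L=\phi^*\OO(1)$, with $\phi$ birational onto its image. Then $\epsilon(L)\ge1$. If $x$ is very general and $j(m)$ is the largest order of jets separated by $mL$ at $x$, then $\liminf j(m)/m\ge\epsilon(L)$. This follows from \cite[thm 5.1.17]{pag}, applied to $\phi(X)$.

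We will need two facts from \cite[lemma 2.1, prop 2.3]{ekl}.

\begin{lemma}[Ein-K\"uchle-Lazarsfeld]\label{lemma:ekl}
Let $X$ and $Y$ be smooth varieties, and let $E$ be an effective divisor on $X\times Y$. Let $Z\subseteq V\subseteq X\times Y$ be subvarieties such that $V$ dominates $X$.
\begin{enumerate}
\item[(a)] For general $(x,y)\in V$, the multiplicity of $E|_{\{x\}\times Y}$ at $y$ is $\mult_VE$.
\item[(b)] If $Y$ is affine and $\OO(E)$ is pulled back from $X$, then there is an effective divisor $E'\sim E$ which does not contain $V$, and satisfies $\mult_ZE'\ge\mult_ZE-\mult_VE$.
\end{enumerate}
\end{lemma}

Small Seshadri constants give rise to fibrations. The next proposition is a variant of the proof of \cite[thm 3.1]{ekl}; see also Hwang and Keum \cite{hk}. We include the argument, since we need a single fibration which accounts for all of the relevant curves. Fix $t>0$. Let us say that a curve $C$ with a base point $x\in C$ is {\em short} if $L\cdot C<t\mult_xC$.

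\begin{prop}\label{prop:short}
There is a fibration $X\dashrightarrow B$, with general fibre $F$ of dimension $r\ge0$, such that
\begin{enumerate}
\item[(a)] every short curve based at a very general point lies in the fibre through this point,
\item[(b)] the fibration is equivariant for all automorphisms of $(X,L)$, and
\item[(c)] $L^r\cdot F\le(rt)^r$ if $r>0$.
\end{enumerate}
\end{prop}

\begin{proof}
The short curves form countably many flat families with irreducible parameter spaces $\mathcal T$. After subdividing these, we can assume that each base point map $\mathcal T\to X$ is either flat or not dominant. Call the families of the first kind, and their members, admissible. All short curves based at a very general point are admissible. Call a closed subset of $X$ saturated if it contains every admissible curve based at one of its points. Let $F_x$ be the smallest saturated set containing $x$.

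Let $Z\subseteq X\times X$ be a closed subvariety containing the diagonal, and write $Z_x=\{z\mid(z,x)\in Z\}$. Given an admissible family, the triples $(C,z,x)$ with $C$ based at $z$ and $(z,x)\in Z$ form the fibre product $\mathcal T\times_XZ$. By flatness, all of its components dominate $Z$. Choose a component, and let $Z'$ be the closure of the union of the corresponding curves $C\times\{x\}$. This is a subvariety containing $Z$, which we call a successor of $Z$. Starting from the diagonal, choose a chain of successors
$$Z_0\subsetneq Z_1\subsetneq\dots\subsetneq Z_j=R$$
which cannot be extended. Then every $R_x$ is saturated. Induction along the chain shows that $R_x\subseteq F_x$ for general $x$, so these sets are equal. Their dimension $r$ is at least $j$.

For general $(z,x)\in R$, we have $F_z\subseteq F_x$. Both are general fibres of $R\to X$, so they have the same pure dimension and the same degree. Therefore $F_z=F_x$. Since $R$ is irreducible, every component of $R_z$ passes through $z$. As $z$ is a smooth point of $F_x$, we see that $F_x$ is irreducible. Thus $x\mapsto[F_x]$ is a fibration over a subvariety $B$ of a Chow variety, and (a) holds. A rational function on $X$ comes from $B$ exactly when it is constant on the short curves based at very general points. This proves (b).

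The same criterion shows that if we repeat the construction on a resolution of a very general fibre, the new base is a point. So in proving (c), we can assume that $X=F$ and $R=X\times X$. Suppose that $L^r>(rt)^r$. By counting sections, we find $m>0$, a dense affine open set $Y\subset X$, and a divisor $E$ on $X\times Y$ in the class $pr_1^*(mL)$, with multiplicity greater than $rtm$ along $Z_0$. Its multiplicity along $Z_j$ is zero, so $\mult_{Z_i}E-\mult_{Z_{i+1}}E>tm$ for some $i$. By lemma \ref{lemma:ekl}(b), there is $E'\sim E$ which does not contain $Z_{i+1}$, and has multiplicity greater than $tm$ along $Z_i$. For a general triple $(C,z,x)$ defining $Z_{i+1}$, the curve $C$ is not contained in $E'_x$. Hence $mL\cdot C>tm\mult_zC$, which is impossible because $C$ is short.
\end{proof}

\section{Hodge norms}

In this section, $S$ is a smooth projective variety of dimension $2k$. A K\"ahler form $\kappa$ on $S$ gives a norm on $H^*(S)$, namely the $L^2$ norm $\|x\|$ of the harmonic representative of $x$. This is the least $L^2$ norm of any representative.

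\begin{lemma}\label{lemma:norms}
With the above notation:
\begin{enumerate}
\item[(a)] If $b$ is represented by a closed real $(1,1)$-form lying between $-\kappa$ and $\kappa$, then $\|bx\|\lesssim\|x\|$.
\item[(b)] If $x$ is a real class of type $(k,k)$, then $\|x\|^2-(-1)^k\int x^2\lesssim\|\kappa x\|^2$.
\item[(c)] If $G$ is an effective $\Q$-divisor and both $\kappa\pm G$ are nef, then $\|G\|^2\lesssim\int G\kappa^{2k-1}$.
\end{enumerate}
\end{lemma}

\begin{proof}
Part (a) is a pointwise estimate. For (b), write $x=x_0+\kappa x_1$ with $x_0$ primitive. The summands are orthogonal for both the inner product and the cup product. We have $(-1)^k\int x_0^2=\|x_0\|^2$ by the Hodge-Riemann relations, so the left side of (b) is at most $2\|\kappa x_1\|^2$. The Lefschetz decomposition gives $\|\kappa x_1\|\lesssim\|\kappa^2x_1\|=\|\kappa x\|$.

For (c), write $G=G_0+c\kappa$ with $G_0$ primitive. The assumptions give $0\le c\le1$. Hence $\|c\kappa\|^2\lesssim c^2\int\kappa^{2k}\le\int G\kappa^{2k-1}$. Also
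$$\|G_0\|^2\lesssim-\int G_0^2\kappa^{2k-2}=c^2\int\kappa^{2k}-\int G^2\kappa^{2k-2},$$
and $-\int G^2\kappa^{2k-2}\le\int G\kappa^{2k-1}$ because $\kappa+G$ is nef.
\end{proof}

Suppose that $S$ is fibred over a $k$-dimensional base, and that we double the metric in the base directions. The square of the norm of the class of a fibre can drop by a factor of $2^k$. The next lemma says that, once this class is excluded, the drop is uniformly smaller.

\begin{lemma}\label{lemma:double}
Let $\ell$ be a closed $(1,1)$-form with $0\le\ell\le\kappa$, which has rank at most $k$ everywhere. Let $\kappa'=\kappa+\ell$. If $x\in H^{k,k}(S)$ and $\int x\kappa'^k=0$, then
$$\|x\|_\kappa^2\le2^k\theta\,\|x\|_{\kappa'}^2,\qquad\text{where }\theta=1-\tfrac12\tbinom{2k}{k}^{-1}.$$
\end{lemma}

\begin{proof}
Let $\xi$ be the $\kappa'$-harmonic representative of $x$. Then $\xi\wedge\kappa'^k$ is a harmonic form of top degree with integral zero, so it vanishes. At a given point, choose a $\kappa'$-unitary coframe which diagonalizes $\kappa$. The eigenvalues $\lambda_i$ of $\kappa'$ relative to $\kappa$ lie in $[1,2]$, and we can assume that $\lambda_i=1$ for $i\notin I_0=\{1,\dots,k\}$. Let $\xi_{IJ}$ be the coefficients of $\xi$. In passing from $\kappa'$ to $\kappa$, the contribution of $\xi_{IJ}$ to $|\xi|^2\,d\!\vol$ is multiplied by
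$$\prod_{i\in I\cap J}\lambda_i\prod_{i\notin I\cup J}\lambda_i^{-1}.$$
This is at most $2^k$, and it is at most $2^{k-1}$ unless $I=J=I_0$. The equation $\xi\wedge\kappa'^k=0$ says that the $\binom{2k}{k}$ coefficients $\xi_{II}$ add up to zero. By Cauchy-Schwarz, $|\xi_{I_0I_0}|^2\le\big(1-\binom{2k}{k}^{-1}\big)\sum|\xi_{IJ}|^2$. The lemma follows by integration.
\end{proof}

We now set up the notation for the main result of this section. Let $Y\to X$ be a morphism of smooth projective varieties, with $\dim Y=k\ge1$ and graph $\Delta\subset X\times Y$. Let $S\to X\times Y$ be a morphism such that $S$ dominates $Y$. Let $a$ and $\ell$ be ample rational classes on $X$ and $Y$ respectively. Put $v=\int_Y\ell^k$, so that $e=\ell^k/v$ is the class of a point of $Y$. Let $G$ be an effective $\Q$-divisor on $S$ such that $M=a+\ell-G$ is nef, and such that every component of $G$ which dominates $Y$ maps into $\Delta$. Set
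$$\mu=-\int_Se\,(-G)^k,\qquad\lambda=\int_S(a+\ell)^{2k}-\int_SM^{2k}.$$

\begin{prop}\label{prop:hodge}
Suppose that $\mu>0$ and $\lambda\le\Lambda\mu v$, where $\Lambda\ge1$. Let $\eta$ be a real class of type $(k,k)$ on $X\times Y$, whose pull back to $S$ satisfies
$$\eta a=\eta\ell=0,\qquad\eta G=\tau eG$$
for some $\tau>0$. Then
$$\tau^2\mu\le C\,v\,(-1)^k\int_S\eta^2,$$
where $C$ depends only on $k$ and $\Lambda$.
\end{prop}

\begin{proof}
Write $q=(-1)^k\int_S\eta^2$. Represent $a$ and $\ell$ by K\"ahler forms on $X$ and $Y$. Choose a K\"ahler form $h$ on $S$, a small number $\delta>0$, and a K\"ahler form in the class $M+\delta h$. For $t\ge1$, let $\|\cdot\|_t$ be the norm attached to the K\"ahler form
$$\kappa_t=a+t\ell+(M+\delta h)+\delta h.$$
Its class is $2a+(t+1)\ell-G+2\delta h$. Lemma \ref{lemma:norms}(a) applies to the classes $t\ell$ and $G$. Below, $o(1)$ denotes a quantity which goes to zero with $\delta$ when $t$ is fixed.

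Both $\kappa_t\pm G$ are nef, $\ell^{k+1}=0$, and $\lambda=\sum_{i=0}^{2k-1}\int G(a+\ell)^iM^{2k-1-i}$ is a sum of nonnegative terms. Therefore lemma \ref{lemma:norms}(c) gives
\begin{equation}\label{eq:G}
\|G\|_t^2\lesssim\int G\kappa_t^{2k-1}\lesssim t^k\int G\kappa_1^{2k-1}\lesssim t^k\lambda+o(1).
\end{equation}

Next we bound $\|\eta\|_t$ from above. We have $\kappa_t\eta=-\tau eG+2\delta h\eta$. Since $e=(t\ell)^k/(t^kv)$, \eqref{eq:G} implies that $\|eG\|_t^2\lesssim\lambda/(t^kv^2)+o(1)$. The class $\eta$ is represented by a form pulled back from $X\times Y$. Its pointwise norm is bounded independently of $\delta$, because $\kappa_t\ge a+\ell$. As $0\le\delta h\le\kappa_t$, the square of the $L^2$ norm of the form $\delta h$ is $\lesssim\int\delta h\,\kappa_t^{2k-1}=o(1)$. Hence $\|\delta h\eta\|_t=o(1)$. So lemma \ref{lemma:norms}(b) yields
\begin{equation}\label{eq:eta}
\|\eta\|_t^2-q\lesssim\Lambda\frac{\tau^2\mu}{t^kv}+o(1).
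\end{equation}

The numbers $N=\int e\kappa_t^k$ and $\int\eta\kappa_t^k=-\tau\mu+o(1)$ do not depend on $t$, because $e\ell=\eta\ell=0$. So there is a constant $c=(\tau\mu+o(1))/N>0$ such that
$$x=\eta+ce$$
satisfies $\int x\kappa_t^k=0$ for all $t$. The assumption on $G$ gives $eaG=0$. Therefore $N\ge\int ea^k=\mu+\int eM^k\ge\mu$. The semipositive form $\ell^k/v$ representing $e$ has pointwise norm $\lesssim1/(t^kv)$ and $L^1$ norm $\lesssim N$. It follows that
$$\|ce\|_t^2\lesssim\frac{c^2N}{t^kv}\le\frac{\tau^2\mu}{t^kv}+o(1).$$
Together with \eqref{eq:eta}, this shows that
\begin{equation}\label{eq:upper}
\|x\|_t^2\le2q+C_1\Lambda\frac{\tau^2\mu}{t^kv}+o(1),
\end{equation}
where $C_1$ depends only on $k$.

In the other direction, $|\int xG^k|=(\tau+c)\mu\ge\tau\mu$, while $\|G^k\|_1^2\lesssim\|G\|_1^2\lesssim\Lambda\mu v+o(1)$. Therefore
\begin{equation}\label{eq:lower}
\frac{\tau^2\mu}{v}\le C_2\Lambda\|x\|_1^2+o(1),
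\end{equation}
where $C_2$ depends only on $k$.

Now take $t=2^j$. Applying lemma \ref{lemma:double} repeatedly, we get $\|x\|_1^2\le\theta^jt^k\|x\|_t^2$. Combine this with \eqref{eq:upper} and \eqref{eq:lower}, and let $\delta\to0$, to obtain
$$\frac{\tau^2\mu}{v}\le2C_2\Lambda\theta^jt^kq+C_1C_2\Lambda^2\theta^j\,\frac{\tau^2\mu}{v}.$$
It remains to choose $j$ so that $C_1C_2\Lambda^2\theta^j\le1/2$.
\end{proof}

\section{The main inequality}

\begin{thm}\label{thm:main}
Let $X$ be a smooth projective variety of dimension $n=k+1\ge2$. Let $\phi:X\to\PP^N$ be a morphism which is birational onto its image, and let $L=\phi^*\OO(1)$. If $Y_0$ is the preimage of a very general hyperplane, then
$$\tau_k(X)\,\epsilon(L)\le C_n\vol\big(K_{Y_0}+(2k+1)L\big).$$
\end{thm}

The proof will follow a series of lemmas, for which we fix some notation. Write $\tau=\tau_k(X)$, which we can assume to be positive, and let
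$$\epsilon=\epsilon(L),\qquad A=K_{Y_0}+(2k+1)L,\qquad d=\vol(A).$$
Let $Y\to Y_0$ be a birational morphism from a smooth projective variety. It will be specified after lemma \ref{lemma:system}; until then any choice will do. Let $i:Y\to X$ be the resulting map, and let $\Delta\subset X\times Y$ be its graph. The subscripts in $L_X$, $L_Y$, etc.\ indicate the factor from which a class is pulled back.

By lemma \ref{lemma:T}, $i^*$ identifies $T^k(X)$ with a primitive sub Hodge structure of $H^k(Y,\Q)$. So the cup product is nondegenerate on it. Choose a basis $\alpha_j$ of $T^k(X)$, and let $\beta_j\in i^*T^k(X)$ be defined by $\int_Yi^*\alpha_j\,\beta_l=\delta_{jl}$. Then
$$\eta=\sum_jpr_1^*\alpha_j\cup pr_2^*\beta_j$$
is a rational class of type $(k,k)$ on $X\times Y$.

\begin{lemma}\label{lemma:eta}
The class $\eta$ has the following properties.
\begin{enumerate}
\item[(a)] $\int_\Delta\eta=\tau$ and $(-1)^k\int\eta^2L_X=\tau$. For every prime divisor $W\subset X$, we have $(-1)^k\int_{W\times Y}\eta^2\ge0$.
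\item[(b)] $\eta b=0$ and $\eta aa'=0$ for all divisor classes $b$ on $Y$ and $a,a'$ on $X$.
\item[(c)] Let $D$ be a smooth projective variety mapping to $X\times Y$. If $D$ does not dominate $Y$, then $\eta$ vanishes on $D$. If $D$ does not dominate $X$, or if its image has dimension at most $k$, then $\eta a$ vanishes on $D$ for every divisor class $a$ on $X$.
\end{enumerate}
\end{lemma}

\begin{proof}
Parts (b) and (c) follow from lemma \ref{lemma:T}. The first equality in (a) is clear. Let $Q_{jl}=\int_Yi^*(\alpha_j\alpha_l)$. Then $\int_Y\beta_j\beta_l=(Q^{-1})_{lj}$, so that
$$\int\eta^2L_X=\int_{Y\times Y}\eta^2=(-1)^k\sum_{j,l}Q_{jl}(Q^{-1})_{lj}=(-1)^k\tau.$$
If $\tilde W$ is a resolution of $W$, then $\eta$ is primitive on $\tilde W\times Y$ for a product polarization, by lemma \ref{lemma:T}(b). The Hodge-Riemann relations give the last inequality.
\end{proof}

Given a line bundle $N$ on $X\times Y$, let $c(N,j)$ be the codimension in $H^0(N)$ of the space of sections vanishing to order at least $j$ along $\Delta$.

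\begin{lemma}\label{lemma:count}
The divisor $A-L$ is effective, and $T_{Y_0}\otimes A$ is generically generated by global sections. For $j\ge1$, we have
$$c(N,j)\le j^n\,h^0(Y,N|_\Delta+jA).$$
\end{lemma}

\begin{proof}
Let $W$ be either $X$ or $Y_0$, and let $w=\dim W$. A general projection gives a generically finite morphism $W\to\PP^w$. Its ramification divisor lies in $|K_W+(w+1)L|$. Since $\Omega^1_{\PP^w}(2)$ is globally generated, $\Omega_W^1(2L)$ is generically generated. So is its $(w-1)$st exterior power $T_W(K_W+2(w-1)L)$. For $W=Y_0$, this proves the first two statements. For $W=X$, we restrict to the general divisor $Y_0$ and dualize, and we get an injection $i^*\Omega_X^1\hookrightarrow A^{\oplus n}$. The conormal bundle of $\Delta$ is $i^*\Omega^1_X$. Therefore
$$c(N,j)\le\sum_{l<j}h^0(Y,S^li^*\Omega_X^1\otimes N|_\Delta)\le\binom{j+k}{n}h^0(Y,N|_\Delta+jA),$$
and the binomial coefficient is at most $j^n$.
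\end{proof}

\begin{lemma}\label{lemma:system}
There is a constant $\gamma>0$, depending only on $k$, for which the following holds. Let $m\gg0$, $u=\lfloor\gamma\epsilon m\rfloor$ and $s=m+4u+1$. Then there is a subspace $U\subset H^0(X,(m+1)L)\otimes H^0(Y,sA)$ such that
\begin{enumerate}
\item[(a)] $U$ defines a birational map, and its elements vanish to order at least $u$ along $\Delta$,
\item[(b)] some element of $U$ vanishes to order at most $u/2$ along $Y_0\times Y$, and
\item[(c)] every subvariety of the base locus of $U$ which dominates both $X$ and $Y$ has dimension $k$.
\end{enumerate}
\end{lemma}

\begin{proof}
The statement does not depend on the choice of $Y$, so let $Y=Y_0$. Assume that $\gamma\le1/2$, and put $s_0=m+2u$. Let $V\subset H^0(X,mL)\otimes H^0(Y,s_0A)$ consist of the sections vanishing to order at least $2u$ along $\Delta$. By lemma \ref{lemma:count}, its codimension is at most $(2u)^nh^0(2s_0A)$. For general $y$, let $\rho$ be the codimension of
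$$V_y=\{\sigma(\cdot,y)\mid\sigma\in V\}\subset H^0(X,mL).$$
A complement $Q$ of one general $V_y$ is a complement of $V_y$ for all $y$ in a dense open set. Hence $Q\otimes H^0(s_0A)$ meets $V$ only in zero. Since $A$ is big, $h^0(2s_0A)/h^0(s_0A)\to2^k$. Thus for large $m$,
\begin{equation}\label{eq:rho}
\rho\le(4u)^n.
\end{equation}

Let $Z\subset X\times Y$ be a subvariety of dimension greater than $k$, which dominates $Y$, and whose image in $X$ is either $X$ or $Y_0$. We claim that if $\gamma$ is small, then some $\sigma\in V$ has order at most $u/2$ along $Z$. Suppose not. The set of points at which $mL$ separates jets of order $\lfloor\epsilon m/2\rfloor$ is Zariski open. It meets $Y_0$ for large $m$, because $Y_0$ contains a very general point of $X$. So it contains $x$ when $(x,y)\in Z$ is general. The fibre $Z_y$ is smooth and positive dimensional at $x$. Choose local coordinates $z_1,\dots,z_n$ at $x$ so that it contains the $z_n$-axis. In the Taylor series of an element of $V_y$, the coefficients of the monomials
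$$z_1^{j_1}\cdots z_k^{j_k}z_n^{j},\qquad j_1+\dots+j_k\le u/2,\quad j\le\epsilon m/4$$
all vanish. These monomials have degree at most $\epsilon m/2$, so they impose independent conditions on $H^0(mL)$. Therefore
$$\rho\ge\frac{(u/2)^k}{k!}\cdot\frac{\epsilon m}{4}\ge\frac{u^n}{2^{k+2}\,k!\,\gamma}.$$
This contradicts \eqref{eq:rho} when $\gamma<(4^n2^{k+2}k!)^{-1}$, and the claim is proved.

We now differentiate along $Y$. Choose a nonzero section $b\in H^0(A)$, and sections $\partial_1,\dots,\partial_k$ which generically span $T_Y\otimes A$. Define
$$D_l:H^0(jA)\to H^0((j+2)A),\qquad D_l(f)=b^{j+1}\partial_l(f/b^j).$$
On the open set where $b\ne0$, we can use $b$ to trivialize $A$. Then $D_l$ becomes the vector field $\partial_l/b$. Let $V'\subset H^0(X,mL)\otimes H^0(Y,(m+4u)A)$ be the span of the sections
$$b^{2(u-j)}D_{l_1}\cdots D_{l_j}\sigma,\qquad0\le j\le u,\quad\sigma\in V.$$
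They vanish to order at least $u$ along $\Delta$. Suppose that $Z$ has dimension greater than $k$ and dominates both factors, and let $(x,y)\in Z$ be general. By the claim and lemma \ref{lemma:ekl}(a), some $\sigma(x,\cdot)$ has order at most $u/2$ at $y$. The $D_l$ span the tangent space at $y$, so $(x,y)$ is not a base point of $V'$.

Finally, let $U$ be spanned by the products of elements of $V'$ and of $H^0(X,L)\otimes H^0(Y,A)$. The last system defines a birational map, and its base locus does not dominate $Y$. This gives (a) and (c). Part (b) follows from the claim applied to $Z=Y_0\times Y$.
\end{proof}

Fix a large $m$. We now choose $Y$ so that the movable part of $|sA|$ is base point free, and we denote this movable part by $sP$. Then $P$ is a nef $\Q$-divisor and $A-P$ is effective. By Fujita's approximation theorem \cite[\S11.4]{pag}, $P^k\to d$ as $s\to\infty$. So we can assume that $P^k\ge d/2$. We regard $U$ as a space of sections of $(m+1)L_X+sP_Y$.

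Take a log resolution $Z'\to X\times Y$ of the base ideal of $U$. On $Z'$, we have
$$(m+1)L_X+sP_Y=H+D,$$
where $D$ is the fixed part and $U$ gives a base point free subsystem of $|H|$. Let $S$ be a general member of it. Since the system defines a birational morphism, $S$ is smooth and irreducible, it dominates $Y$, and it maps birationally to a divisor $\bar S\subset X\times Y$. Let $\mu=\mult_\Delta\bar S$.

\begin{lemma}\label{lemma:S}
We have $\mu\ge u/2$ and $(-1)^k\int_S\eta^2\le(m+1)\tau$. Moreover, $\eta a$ vanishes on $S$ for every divisor class $a$ on $X$.
\end{lemma}

\begin{proof}
The member of $U$ corresponding to $S$ is $\bar S+\Phi$, where $\Phi$ is the fixed divisor on $X\times Y$. By lemma \ref{lemma:system}(c), every component of $\Phi$ is pulled back from $X$ or from $Y$. The only such divisor containing $\Delta$ is $Y_0\times Y$, and its coefficient is at most $u/2$. This gives the bound on $\mu$. By lemma \ref{lemma:eta}(a) and (b),
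$$(-1)^k\int_S\eta^2=(m+1)\tau-(-1)^k\int_\Phi\eta^2\le(m+1)\tau.$$
Every component of $D$ maps into the base locus of $U$. So $\eta a$ vanishes on it, by lemmas \ref{lemma:system}(c) and \ref{lemma:eta}(c). Since $\eta aL_X=\eta P_Y=0$, we conclude that $\eta aH=0$ on $Z'$. Now apply lemma \ref{lemma:deligne}.
\end{proof}

It remains to construct the divisor $G$ required by proposition \ref{prop:hodge}. We will use restricted volumes \cite[thm 2.13, cors 2.15, 2.17]{elmnp}. Suppose that $N$ is a $\Q$-divisor on a smooth projective variety, and that $W$ is a $w$-dimensional subvariety not contained in the augmented base locus $\mathbf B_+(N)$. Then, for divisible $p\to\infty$, the image of $H^0(pN)$ on $W$ has dimension asymptotic to $\vol_{|W}(N)\,p^w/w!$. The number $\vol_{|W}(N)$ is also the limit of $p^{-w}$ times the self intersection on $W$ of the movable part of $|pN|$. It equals $N^w\cdot W$ when $N$ is nef.

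\begin{lemma}\label{lemma:G}
Let $\omega=2L_X+2L_Y+P_Y$. After replacing $S$ by a smooth modification, there is an effective $\Q$-divisor $G$ on $S$ such that
\begin{enumerate}
\item[(a)] over a dense open subset of $Y$, $G$ is the divisor defined by the ideal of $\Delta$, and
\item[(b)] $\omega-G$ is nef, and $\int_S\omega^{2k}-\int_S(\omega-G)^{2k}\lesssim\mu d$.
\end{enumerate}
\end{lemma}

\begin{proof}
For $p$ divisible by $s$, let $R_p\subset H^0(p\omega)$ consist of the sections vanishing to order at least $p$ along $\Delta$. The sections $f(x)g(i(y))-g(x)f(i(y))$, with $f,g\in H^0(X,L)$, generate the ideal $I_\Delta$ over a dense open subset of $Y$, because $\phi$ is birational and $Y_0$ is general. Over this set, the base ideal of $R_p$ is $I_\Delta^p$. We can identify $R_p$ with $H^0(p(\omega-E))$, where $E$ is the exceptional divisor of the blow up of $\Delta$. Both $\omega$ and $\omega-E$ are big, and they do not depend on $S$. Since $S$ was general, we can assume that its image lies in neither of their augmented base loci.

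Let $c_p=c(p\omega,p)$. Lemma \ref{lemma:count} shows that for large $p$,
$$c_p\le p^nh^0(6pA)\lesssim d\,p^{2k+1}.$$
Let $\nu$ be the least multiple of $s$ which is at least $\mu$. As $\epsilon\ge1$, we have $s\lesssim u\lesssim\mu$, and so $\nu\lesssim\mu$. The bound on $c_p$ implies that
\begin{equation}\label{eq:diff}
c_p-c_{p-\nu}\lesssim d\,\nu\,p^{2k}\lesssim d\,\mu\,p^{2k}
\end{equation}
for infinitely many multiples $p$ of $\nu$. We have
$$\nu\omega-\bar S\sim\Phi+(2\nu-m-1)L_X+2\nu L_Y+(\nu-s)P_Y.$$
If $Y_0\times Y$ occurs in $\Phi$, we can move it in $|L_X|$. So this line bundle has a section which is not identically zero on $\Delta$. Multiplication by this section preserves orders of vanishing along $\Delta$. Therefore
$$c(p\omega-\bar S,\,p-\mu)\ge c((p-\nu)\omega,\,p-\mu)\ge c_{p-\nu}.$$
The elements of $R_p$ vanishing on $\bar S$ correspond to the sections of $p\omega-\bar S$ vanishing to order at least $p-\mu$ along $\Delta$. Hence
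$$\dim R_p|_{\bar S}\ge h^0(p\omega)-h^0(p\omega-\bar S)-(c_p-c_{p-\nu}).$$
The difference of the first two terms is asymptotic to $(\int_S\omega^{2k})\,p^{2k}/(2k)!$. So by \eqref{eq:diff}, the restricted volume of $\omega-E$ along the strict transform of $\bar S$ is at least $\int_S\omega^{2k}-C_n\mu d$.

Take $p$ large and divisible. Modify $S$ so that the base ideal of $R_p$ pulls back to an invertible sheaf $\OO_S(-pG)$. Then (a) holds, and $p(\omega-G)$ is the movable part of $R_p$ on $S$. Thus $\omega-G$ is nef, and its self intersection is as close to the restricted volume as we wish. This proves (b).
\end{proof}

\begin{proof}[Proof of theorem \ref{thm:main}]
Let $S$ and $G$ be as in lemma \ref{lemma:G}. The conclusions of lemma \ref{lemma:S} are not affected by the modification. Let $a$ and $\ell$ be obtained from $2L$ and $2L+P$ by adding small ample classes on $X$ and $Y$ respectively. Then $a+\ell-G$ is nef. In the notation of proposition \ref{prop:hodge}, we have $\lambda\lesssim\mu d$ by continuity. Since $P^k\ge d/2$ and $3A-(2L+P)$ is effective, we also have $d/2\le v\le4^kd$. Thus $\lambda\lesssim\mu v$.

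By lemma \ref{lemma:G}(a), the components of $G$ which dominate $Y$ map into $\Delta$. On such a component, $\eta$ restricts to $\tau e$. On a resolution of any other component, both $\eta$ and $e$ vanish by lemma \ref{lemma:eta}(c). Therefore $\eta G=\tau eG$. For general $y$, the fibre of $S$ is a resolution of the hypersurface $\bar S_y\subset X$, and $G$ is cut out on it by the maximal ideal of $i(y)$. Hence $-\int_Se(-G)^k=\mult_{i(y)}\bar S_y$. This equals $\mu$ by lemma \ref{lemma:ekl}(a), with the factors exchanged. Finally, $\eta a=\eta\ell=0$ on $S$ by lemmas \ref{lemma:S} and \ref{lemma:eta}(b).

So proposition \ref{prop:hodge} applies, with $\Lambda$ depending only on $k$. Together with lemma \ref{lemma:S}, it gives
$$\tau^2\,\frac u2\le\tau^2\mu\lesssim d\,(-1)^k\int_S\eta^2\le d\,(m+1)\,\tau.$$
Since $u=\lfloor\gamma\epsilon m\rfloor$ and $m$ is large, we conclude that $\tau\epsilon\lesssim d$.
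\end{proof}

\section{The fibration theorem}

We return to the setting of theorem \ref{thm:fib}, so that $0<k<n$ are arbitrary.

\begin{lemma}\label{lemma:vol}
If $Y\subset X$ is the preimage of a general linear subspace, with $\dim Y=k$, then
$$\vol\big(K_Y+(2k+1)L\big)\le\vol\big(K_X+(2n+1)L\big).$$
\end{lemma}

\begin{proof}
By \cite[thm 1.2]{bchm}, the birational morphism $X\to\phi(X)$ has a relative canonical model $X_c$. This has canonical singularities, and $K_{X_c}$ is ample over $\phi(X)$. Every $K_{X_c}$-negative extremal ray is spanned by a curve $C$ with $-K_{X_c}\cdot C\le2n$ \cite{kawamata}. Such a curve is not contracted in $\phi(X)$, so $L\cdot C\ge1$. By the cone theorem, $K_{X_c}+2nL$ is nef. Let $P=K_{X_c}+(2n+1)L$.

Neither volume changes if we blow up $X$, so we can assume that $X$ maps to $X_c$. Then $K_X+(2n+1)L=P+E$, where $E$ is effective and exceptional over $X_c$. Since $Y$ is general, it maps birationally to a normal subvariety of $X_c$, and $E|_Y$ is exceptional for this map. By adjunction, $K_Y+(2k+1)L$ is the restriction of $K_X+(n+k+1)L$. As $L$ and $P-L$ are nef, its volume is at most
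$$\vol((P+E)|_Y)=P^k\cdot L^{n-k}\le P^n=\vol\big(K_X+(2n+1)L\big).\qedhere$$
\end{proof}

\begin{proof}[Proof of theorem \ref{thm:fib}]
We can assume that $\tau_k(X)>0$, since otherwise we take $B$ to be a point. Let $V=\vol(K_X+(2n+1)L)$. Choose a very general pair $(X',x)$, where $X'$ is a $(k+1)$-dimensional preimage of a linear subspace and $x\in X'$. By lemma \ref{lemma:T}(d), $\tau_k(X)\le\tau_k(X')$. So theorem \ref{thm:main} and lemma \ref{lemma:vol} show that
$$\epsilon(L|_{X'},x)<t,\qquad\text{where }t=C_nV/\tau_k(X).$$
Thus $X'$ contains a short curve based at $x$. Apply proposition \ref{prop:short} to $X$ with this value of $t$. The curve lies in the fibre $F$ through $x$. Now $X'$ is cut out by $n-k-1$ general hyperplanes through $\phi(x)$, and $\phi$ is an embedding near $x$. If $\dim F$ were less than $n-k$, then $x$ would be an isolated point of $F\cap X'$. Therefore $r=\dim F\ge n-k$. The proposition gives the equivariance, and the bound $(L^r\cdot F)^{1/r}\le nt$.
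\end{proof}

\begin{proof}[Proof of corollaries \ref{cor:cdf} and \ref{cor:chi}]
Blow up $X$ so that the movable part $L$ of $|mK_X|$ is base point free. Then
$$\vol\big(K_X+(2n+1)L\big)\le(1+(2n+1)m)^n\vol(X).$$
So the theorem gives
$$h^{k,0}(X)\,(\deg\phi_m(F))^{1/r}\lesssim m^n\vol(X).$$
For corollary \ref{cor:cdf}, choose $m$ depending only on $n$. Then $\deg\phi_m(F)$ is bounded in terms of $n$ and $c$. Hence $F$ is birational to a hypersurface of bounded degree.

The same inequality gives the bound on $h^{k,0}$ in corollary \ref{cor:chi} for $0<k<n$. For $k=0$, it holds because $\delta\le L^n\le m^n\vol(X)$. The bound on the Euler characteristic follows from
\begin{equation}\label{eq:chi}
\chi(\omega_X)=\sum_{k=0}^n(-1)^{n-k}h^{k,0}(X)\ge-\sum_{k<n}h^{k,0}(X).
\end{equation}
Finally, through any point of a positive dimensional variety of degree $D$, there is a curve of degree at most $D$. Its geometric genus is less than $D^2$. So the last hypothesis of the corollary implies that $\delta\ge g^{1/(2n)}$.
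\end{proof}

The next two examples show that the estimates have the right order as $g\to\infty$.

\begin{ex}\label{ex:product}
Let $C$ be a nonhyperelliptic curve of genus $g\ge3$, let $X=C^n$, and let $L=K_X$. Any $r$-dimensional subvariety $F$ projects onto some product of $r$ factors, so $(L^r\cdot F)^{1/r}\ge2g-2$. We have $h^{n-1,0}(X)=ng^{n-1}$, while $\vol(K_X+(2n+1)L)\lesssim g^n$. Thus both sides of theorem \ref{thm:fib} have order $g^n$ when $k=n-1$.
\end{ex}

\begin{ex}\label{ex:hyper}
This is the hyperelliptic version of a construction in \cite{el}. Let $n\ge3$ be odd, and let $C$ be hyperelliptic of genus $g$. Let $X$ be a resolution of the quotient of $C^n$ by the diagonal involution. The quotient has canonical singularities, and $\vol(X)=n!(2g-2)^n/2$. Products of two tricanonical forms on $C^n$ of the same parity show that $\phi_6$ is a birational morphism on the quotient. As in the previous example, $\delta\ge g$. The invariant holomorphic forms on $C^n$ are those of even degree. Therefore
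$$\chi(\omega_X)\le-ng^{n-1},\qquad\text{while }\ \vol(X)/\delta\lesssim g^{n-1}.$$
\end{ex}

\section{Finite covers}

Let $X$ be a smooth projective variety of dimension $n$, with a very ample line bundle $H_0$. Let $L=K_X+(n+2)H_0$. If $X'\to X$ is a connected \'etale cover of degree $N$, then $H_0$ pulls back to an ample and globally generated bundle. So $L$ pulls back to a very ample bundle, by \cite[ex 1.8.23]{pag}. Volumes are multiplied by $N$. Therefore, for $0<k<n$, theorem \ref{thm:fib} gives a fibration $X'\dashrightarrow B$ with $\dim B\le k$, whose general fibre satisfies
\begin{equation}\label{eq:cover}
\frac{\tau_k(X')}{N}\le\frac{C_X}{(\deg_LF)^{1/n}}.
\end{equation}
The constant $C_X$ does not depend on the cover.

Let $H$ be a closed normal subgroup of the profinite completion $\hat\pi_1(X)$. As in \cite{arapura}, an $H$-tower $X_j\to X$ is given by a decreasing sequence of open subgroups with intersection $H$.

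\begin{cor}\label{cor:tower}
Suppose that for every positive dimensional subvariety $W$ through a very general point of $X$, the fundamental group of the normalization of $W$ has infinite image in $\hat\pi_1(X)/H$. Then for every $H$-tower and every $k<n$,
$$\lim_{j\to\infty}\frac{\tau_k(X_j)}{\deg(X_j/X)}=0.$$
Consequently $\chi(\omega_X)\ge0$.
\end{cor}

\begin{proof}
The degrees of the covers tend to infinity, which settles the case $k=0$. Otherwise, let $F_j\subset X_j$ be a very general fibre as in \eqref{eq:cover}, and let $W_j$ be its image in $X$. It suffices to show that $\deg_LF_j\to\infty$. If not, we can pass to a subsequence on which both $\deg_LW_j$ and $\deg(F_j/W_j)$ are bounded. The subvarieties of bounded degree form finitely many families. After stratifying the parameter spaces, their normalizations form topologically locally trivial families \cite{verdier}. So the fundamental groups of the normalizations of the $W_j$ give only finitely many conjugacy classes of subgroups $\Gamma_j\subset\hat\pi_1(X)/H$, and these subgroups are infinite. By compactness, $X_j$ eventually dominates any given Galois cover whose group is a quotient of $\hat\pi_1(X)/H$. Therefore the least size of an orbit of $\Gamma_j$ on a fibre of $X_j\to X$ tends to infinity. But $\deg(F_j/W_j)$ is the size of such an orbit, and this is a contradiction.

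The last statement follows by applying \eqref{eq:chi} to $X_j$, because $\chi(\omega_{X_j})=\deg(X_j/X)\,\chi(\omega_X)$.
\end{proof}

\begin{cor}\label{cor:simple}
Let $X'\to X$ be a connected Galois \'etale cover with finite simple group $G$, and let $0<k<n$. Then either the cover is birationally the pull back of a possibly ramified $G$-cover of a variety of dimension at most $k$, or
$$\tau_k(X')\le C_X\,|G|^{1-1/n}.$$
\end{cor}

\begin{proof}
The fibration $X'\dashrightarrow B$ is equivariant, so $G$ acts on the function field of $B$. Since $G$ is simple, this action is either faithful or trivial. In the first case, the cover is birationally pulled back from $B\dashrightarrow B/G$. In the second, $G$ preserves the general fibre $F$ and acts freely on it. Then $\deg_LF\ge|G|$, and we conclude by \eqref{eq:cover}.
\end{proof}

\end{document}
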